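\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\veps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\calH}{\mathcal H}
\newcommand{\calU}{\mathcal U}
\newcommand{\calW}{\mathcal W}
\newcommand{\calR}{\mathcal R}
\newcommand{\calE}{\mathcal E}
\newcommand{\cn}{\lceil\nu\rceil}

\begin{document}

\title[Instability of co-rotational Wave Maps blow up]{On instability and conditional stability of polynomial rate blow up for the critical co-rotational Wave Maps problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the co-rotational blow up solutions with scaling parameter $\lambda(t)=t^{-1-\nu}$ built in \cite{KST,GaoKr}. For every $\nu>0$ we show that arbitrarily small, smooth, compactly supported perturbations remove the singularity. This disproves the stability theorem of \cite{KM}. In its place we prove, for every $\nu>0$, that these solutions are stable with codimension exactly $\lceil\nu\rceil+1$. For $\nu<\frac12$ the stable data form a Lipschitz manifold of codimension two in $H^2\times H^1$. The proofs use energy estimates in physical space.
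\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Wave Map $\R^{2+1}\to S^2$ is called co-rotational if it sends the point with polar coordinates $(r,\vartheta)$ to the point with polar angle $u(t,r)$ and longitude $\vartheta$. The equation then reads
\begin{equation}\label{eq:WM}
-u_{tt}+u_{rr}+\frac1ru_r=\frac{n(u)}{r^2},\qquad n(u)=\frac12\sin 2u .
\end{equation}
We let time decrease towards $t=0$ and work in the cone $0\le r\le t\le t_0$. The local energy
\[
\calE(t)=\frac12\int_0^t\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)\,r\,dr
\]
cannot increase as $t$ decreases. The static solutions $Q_m(r)=2\arctan(r/m)$ have total energy $2$. By Struwe's theorem \cite{Struwe}, refined to a full soliton resolution in \cite{DKMM,JL}, a singularity concentrates at least one copy of $Q_m$. It therefore needs energy at least $2$ in every section of its backward light cone.

Singularities do form. Rapha\"el and Rodnianski \cite{RaRod} found a stable regime with smooth data, whose rate was sharpened in \cite{Kim}, and Jeong \cite{Jeong} found a sequence of slower regimes. Krieger, Schlag and Tataru \cite{KST}, for $\nu>\frac12$, and Gao and Krieger \cite{GaoKr}, for all $\nu>0$, constructed solutions
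\[
u_\nu=Q_{\mu(t)}+o(1),\qquad \mu(t)=\lambda(t)^{-1}=t^{1+\nu},
\]
of regularity $H^{1+\nu-}$; see also \cite{JLR}. We call them \emph{KST solutions}. The properties of the construction that we use are listed in Section~\ref{sec:prelim}. It was suggested in \cite{KST} that these solutions are only conditionally stable, with a codimension growing with $\nu$.

Later, Krieger and Miao \cite[Theorem 1.1]{KM} stated that for small $\nu$ \emph{every} small $H^4\times H^3$ perturbation of the data blows up at the same point with the same $\lambda(t)$. A version without symmetry, for smooth perturbations supported in $r<t_0/2$, is stated in \cite[Theorem 1.1]{KMS}. It is natural to try to extend these statements to all $\nu$. We show instead that stability fails for every $\nu>0$. Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,\frac14]$ and supported in $[0,\frac12)$.

\begin{theorem}\label{thm:A}
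Let $\nu>0$, let $u_\nu$ be a KST solution, and let $t_0$ be sufficiently small. Put $Y(t,r)=-2r/(r^2+\mu(t)^2)$. For all sufficiently small $\delta>0$, the solution of \eqref{eq:WM} with data
\[
(u_\nu,\partial_tu_\nu)+\delta\,\chi(r/t_0)\,(Y,\partial_tY)\qquad\text{at } t=t_0
\]
exists down to a time $t_*>0$ at which $\calE(t_*)<2$. In particular, it has no singularity in the closed cone, vertex included.
\end{theorem}

The conclusion of \cite[Theorem 1.1]{KM} forces $u(t,t)\to\pi$, hence $\calE(t)\ge2$ for all $t$. So that theorem is false. The same example contradicts \cite[Theorem 1.1]{KMS}. Section~\ref{sec:KM} locates the step in \cite{KM} at which the growing modes are lost.

Our second theorem gives the correct stability statement. Let $\|w\|_{H^i}$ be the Sobolev norm of $w(r)e^{\sqrt{-1}\vartheta}$ on the disc of radius $t$, and let $\calH^k=H^k\times H^{k-1}$ at $t=t_0$. Let $u[p]$ be the solution with data $(u_\nu,\partial_tu_\nu)+p$, and set
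\[
\|w\|_{E(t)}^2=\int_0^t\Big(w_t^2+w_r^2+\frac{w^2}{r^2}\Big)\,r\,dr .
\]

\begin{theorem}\label{thm:B}
Let $\nu>0$ and $k=\cn+1$. Let $u_\nu$ be a KST solution, and let $t_0$ be sufficiently small. There are $c_0,C>0$ such that every small $p\in\calH^k$ satisfies exactly one of the following:
\begin{itemize}
\item[(S)] $u[p]$ exists in the whole cone, and $\|u[p]-u_\nu\|_{E(t)}\le C\|p\|\,t^{\cn-\nu}|\log t|^{-1/4}$ for $0<t\le t_0$;
\item[(U)] $\|u[p]-u_\nu\|_{E(t)}\ge c_0$ at some time of its existence.
\end{itemize}
The set $\calW$ of those $p$ satisfying {\rm(S)} has codimension exactly $k$, in the following sense. There is a $k$-dimensional space $\calU$ of smooth data such that:
\begin{itemize}
\item[(i)] for every small $p\in\calH^k$ there is $q\in\calU$ with $\|q\|\le C\|p\|$ and $p+q\in\calW$;
\item[(ii)] if $p\in\calH^k$ and $q\in\calU$ are small and $p+q\in\calW$, then $\|q\|\le C\|p\|$. In particular, $\calW\cap\calU=\{0\}$ near the origin;
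\item[(iii)] if $\nu<\frac12$, then $q$ in {\rm(i)} is unique and is a Lipschitz function of $p$. Thus $\calW$ is, near the origin, a Lipschitz manifold of codimension two in $H^2\times H^1$.
\end{itemize}
\end{theorem}

\begin{remark}
In case {\rm(S)} the solution blows up at the vertex with the same $\lambda(t)$. So the conclusion of \cite{KM} holds after imposing $\cn+1$ conditions, for all $\nu>0$. For $\nu\le1$ it needs two derivatives less than in \cite{KM}. We do not prove uniqueness of $q$ for $\nu\ge\frac12$.
\end{remark}

\section{Outline of paper}

The mechanism is simple. Pairing the linearized equation with the truncated resonance gives formally, for a change $d(t)$ of the scale $\mu(t)$,
\[
|\log t|\,d_{tt}=O(t^{-2}d+t^{-1}d_t)+\text{radiation}.
\]
Because of the logarithm, the solutions $d\approx1$ and $d\approx t$ survive, and both dominate $\mu$. Smooth radiation adds $d\approx t^2,t^3,\dots$, up to logarithms. There are $\cn+1$ exponents below $1+\nu$.

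Section~\ref{sec:prelim} treats the limited regularity of $u_\nu$. Section~\ref{sec:eta} derives the equation for the main unknown $\eta$. Section~\ref{sec:A} proves Theorem~\ref{thm:A} and does not use the later sections. Sections~\ref{sec:modes}--\ref{sec:B} prove Theorem~\ref{thm:B}. The energy estimate in Section~\ref{sec:energy} has no logarithmic loss, which allows us to include integer $\nu$.

Several tools are borrowed. The nonlinear first order quantity $\eta$ is that of \cite{BKT}. The factorization of the linearized operator, and the favorable sign in the resulting energy identity, come from \cite{RodSter,RaRod}. Gaining a logarithm from a truncated resonance is familiar from \cite{RaRod,JLR}. The topological shooting argument is as in \cite{CMM,Jeong}.

\section{The unperturbed solution and the Cauchy problem near it}\label{sec:prelim}

We write
\[
s=-t,\quad \sigma=|\log t|,\quad b=\frac\mu t=t^\nu,\quad R=\frac r\mu,\quad Q=Q_\mu,\quad \Lambda=\sin Q=\frac{2R}{1+R^2}.
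\]
A prime on a function of time means $d/d\sigma=t\partial_s$. For functions of $r$, the symbols $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2((0,t),r\,dr)$. Constants $C,c>0$ may depend on $u_\nu$. They do not depend on $t_0$, except in comparisons with the norm of $\calH^k$.

\subsection{Properties of $u_\nu$}
A KST solution has the form $u_\nu=Q+h$, $h=u^e+\veps$, with the following properties.
\begin{itemize}
\item[(P1)] For $r\le t/2$ and all $i,i'$, we have $|(t\partial_t)^i(r\partial_r)^{i'}u^e|\lesssim b^2R^3\la R\ra^{-2}\log(2+R)$.
\item[(P2)] For $i+i'\le\cn$, we have $t^{i+i'}\|\partial_t^i\partial_r^{i'}u^e\|_{L^2((t/4,t),\,dr/t)}\lesssim b\sigma$.
\item[(P3)] For some $l\in(\cn,1+\nu)$, the pair $(u_\nu,\partial_tu_\nu)$ is continuous with values in $H^l\times H^{l-1}$. Moreover $\|\partial_t^i\veps\|_{H^{l-i}}\lesssim t^K$ for $0\le i\le\cn$.
\end{itemize}
The exponent $K$ can be prescribed in the construction, and we take it large in terms of $\nu$. Properties (P1) and (P2) follow from the inclusion $u^e\in(t\lambda)^{-2}IS^3(R\log R,\mathcal Q)$; see \cite[Section 2]{KST} and \cite[Section 3]{GaoKr}. For $i\le1$, (P3) is \cite[Theorem 1.1]{KST} if $\nu>\frac12$, and is the outcome of the fixed point argument in \cite{GaoKr} otherwise. The cases $i\ge2$ occur only for $\nu>1$. They follow from the equation for $\veps$, since $H^l$ is then an algebra for $u/r$ on $\R^4$. Nothing else about $u_\nu$ will be used.

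\begin{lemma}\label{lem:Theta}
Let $\nu\le1$ and $\Theta(t)=\|\la\log r\ra^2r^{-1}\veps\,(|\veps_r|+|\veps|/r)\|$. Then $\int_{t/2}^t\Theta\lesssim t^{K'}$, where $K'\to\infty$ as $K\to\infty$.
\end{lemma}

\begin{proof}
Put $u=u_\nu$, $\delta=\min(l-1,\frac12)$, $\mathcal I=[t/2,t]$, and $e_\rho^2=\int_{\rho/2}^{2\rho}(u_r^2+u^2/r^2)\,r\,dr$ for $\rho\le t/8$. The exponents $C$ below do not depend on $K$. By Hardy's inequality, $\sup_{r\sim\rho}|u|\lesssim e_\rho\lesssim t^{-C}\rho^\delta$. Hence $|u|\le\frac1{10}$ for $r\le r_0=t^C$.

For $\varphi=r^{1/2}u$ and $p(u)=\frac12\sin^2u-\frac18u^2$, the equation gives
\[
\partial_t(\varphi_t\varphi_r)=\partial_r\Big(\frac{\varphi_t^2+\varphi_r^2}2-\frac{p(u)}r\Big)-\frac{p(u)+\frac12up_u(u)}{r^2}.
\]
Integrate over $\mathcal I\times[\rho,r_1]$, choosing $r_1\sim r_0$ by averaging. With $\Pi(\rho)=\int_{\mathcal I}\int_\rho^{r_1}u^2r^{-2}$, we obtain
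\[
\frac12\int_{\mathcal I}(\varphi_t^2+\varphi_r^2)(\rho)\,dt+0.7\,\Pi(\rho)\le t^{-C}-\frac38\rho\,\partial_\rho\Pi(\rho).
\]
If $0.7\,\Pi$ exceeded $t^{-C}$ somewhere, $\Pi$ would grow faster than $\rho^{-3/2}$ as $\rho\to0$. But $\Pi\lesssim\rho^{-1}$. So $\Pi\lesssim t^{-C}$, and averaging in $\rho$ gives $\int_{\mathcal I}e_\rho^2\lesssim t^{-C}\rho$.

Next, $v=u/r$ solves the radial wave equation on $\R^{4+1}$ with source $(u-n(u))/r^3$. The dyadic piece of this source at $r\sim\rho$ has $\dot H^{\delta/2}$ norm $\lesssim\rho^{-1-\delta/2}e_\rho^3$. Its $L^1_t\dot H^{\delta/2}$ norm is therefore $\lesssim t^{-C}\rho^{\delta/2}$, which is summable. We apply to $\chi(4r/t)v$ the estimate \cite{FW}
\[
\big\||x|^{-a}e^{\sqrt{-1}\,t|\nabla|}g\big\|_{L^2(\R^{4+1})}\lesssim\|g\|_{\dot H^{a-1/2}},\qquad\tfrac12<a<2,
\]
with $a=\frac{1+\delta}2$ for $\nabla v$ and $a=\frac{3+\delta}2$ for $v$. This yields $\int_{\mathcal I}e_\rho^2\lesssim t^{-C}\rho^{1+\delta}$.

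By (P1), the same bound holds for $e_\rho(\veps)$. By (P3), also $e_\rho(\veps)\lesssim t^{K-C}$. Now $\Theta\lesssim\sum_\rho\la\log\rho\ra^2\rho^{-1}e_\rho(\veps)^2$, summed over dyadic $\rho$. Split this sum at $\rho=t^K$.
\end{proof}

The same proof shows that $u^2/r\in L^1_tL^\infty_r$ locally in time, for any solution that is continuous in $H^l\times H^{l-1}$ with $l>1$. By the energy inequality, such solutions are determined by their data. In particular, the solutions considered in \cite{KM} coincide with ours.

\subsection{The perturbed solution}
Write $u=u_\nu+w$.

\begin{lemma}\label{lem:Cauchy}
Let $2\le k\le\cn+1$. Data in $\calH^k$ give a maximal solution such that $\partial_s^iw$ is continuous in $H^{k-i}$ for $i\le k$. It depends in a $C^1$ way on the data. It can be continued past any positive time up to which $|w|+r|w_r|\lesssim r\la\log r\ra$ if $k=2$, or $|w|\lesssim r$ if $k\ge3$.
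\end{lemma}

\begin{proof}
The function $z=w/r$ solves a radial wave equation on $\R^{4+1}$, and the Sobolev norms of $z$ are equivalent to those of $w$. The nonlinearity $(u-n(u))/r^3$ is an entire function of $u/r$ and $r^2$. For $k\ge3$ we have $l>\max(2,k-1)$, and the standard theory with Moser's estimates applies.

For $k=2$, the quantity $M=\sup(|w|/r+|w_r|)/\la\log r\ra$ is bounded by $\|w\|_{H^2}$. The $H^1$ norm of the source is at most a constant times the $L^2$ norm of
\[
M\la\log r\ra\Big(\frac{|u_\nu|}r+M\la\log r\ra\Big)\Big(|\partial_ru_\nu|+\frac{|u_\nu|}r+M\la\log r\ra\Big).
\]
Its derivatives with respect to $w$ obey analogous bounds. These bounds are locally integrable in time, by (P1)--(P3) and Lemma~\ref{lem:Theta}. The contraction argument and the continuation criterion follow.
\end{proof}

Put $h_1=\chi(r/t)u^e$. We split the effect of $h$ on the equation for $w$ as
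\[
-r^{-2}\big[n(Q+h+w)-n(Q+h)-n(Q+w)+n(Q)\big]=\Phi+F,
\]
where $\Phi=\Phi(t,r,w)$ is the same expression with $h_1$ in place of $h$. Thus, with $n_{uu}=-2\sin 2u$,
\begin{align*}
\Phi&=-\frac{h_1w}{r^2}\int_0^1\!\!\int_0^1n_{uu}(Q+\tau h_1+\tau'w)\,d\tau\,d\tau',\\
F&=-\frac{(h-h_1)w}{r^2}\int_0^1\!\!\int_0^1n_{uu}(Q+h_1+\tau(h-h_1)+\tau'w)\,d\tau\,d\tau'.
\end{align*}
The term $F$ contains all of the non-smooth part of $u_\nu$.

\begin{lemma}\label{lem:F}
There is a function $\gamma$ with $\int_\sigma^{\sigma+1}\gamma\lesssim b\sigma$, and with $\gamma=b\sigma$ if $\nu>1$, such that the following holds. Let $2\le k\le\cn+1$ and $D\le1$. Suppose that, for $i\le k-2$, the quantity $t^i(|\partial_s^iw|+r|\partial_r\partial_s^iw|)$ is $\lesssim D$ for $r\ge t/4$, and $\lesssim D\mu^{-2}r\la\log r\ra$ everywhere. Then for $i\le k-2$,
\[
t^{i+1}\|\partial_s^iF\|\lesssim b\sigma D,\qquad t^{i+2}\big(\|\partial_r\partial_s^iF\|+\|r^{-1}\partial_s^iF\|\big)\lesssim\gamma D .
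\]
\end{lemma}

\begin{proof}
For $r\ge t/4$, use the Leibniz rule, (P2) and (P3). Derivatives of $h$ of order less than $\cn$ are bounded pointwise, and at most one factor has order $\cn$.

For $r\le t/4$ we have $h-h_1=\veps$. Up to factors of size $t^{-C}$, each term is $r^{-2}$ times a derivative of $\veps$, a derivative of $w$, and a third factor. The third factor is either $O(t^{-C}r\la\log r\ra)$ or another derivative of $\veps$. In the first case we use Hardy's inequality in the form
\[
\|\la\log r\ra^2(|\partial_r\partial_s^i\veps|+|\partial_s^i\veps|/r)\|\lesssim t^{K-C}.
\]
This also proves the first assertion in the second case, because $\partial_s^i\veps$ is bounded. It remains to prove the second assertion when there are two factors of $\veps$. If $\nu>1$, one of them carries at most $\cn-2$ time derivatives. That factor and its $r\partial_r$ derivative are $O(t^{K-C}r)$, and we are back in the first case. If $\nu\le1$, then $i=0$, and we take $\gamma=b\sigma+t^{-C}\Theta$.
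\end{proof}

\section{Passage to a first order quantity}\label{sec:eta}

Set $U=Q+w$ and
\begin{gather*}
\eta=U_r-\frac{\sin U}r,\qquad A=\partial_r-\frac{\cos U}r,\qquad A^*=-\partial_r-\frac{1+\cos U}r,\\
V=\frac{2(1+\cos U)}{r^2},\qquad H=-\partial_r^2-\frac1r\partial_r+V,\qquad a=\frac{U_s\sin U}r .
\end{gather*}
Direct computation gives $U_{rr}+U_r/r-n(U)/r^2=-A^*\eta$, $\;AA^*=H+\eta\sin U/r$, and $V_s=-2a/r$. Hence
\begin{equation}\label{eq:first}
\eta_s=AU_s,\qquad w_{ss}=-A^*\eta+\Phi+F.
\end{equation}
Differentiate once more, and use $(\partial_r-\cos Q/r)Q_{ss}=-Q_s^2\sin Q/r$. This gives
\begin{equation}\label{eq:eta}
\eta_{ss}+H\eta=S_0+\Err_0,
\end{equation}
where $\Err_0=-\eta^2\sin U/r+\Phi_w\eta+AF$ and
\[
rS_0=U_s^2\sin U-Q_s^2\sin Q-(\cos U-\cos Q)Q_{ss}+r\Phi_r+(\sin U-\sin Q)\Phi_w-\Phi\cos U .
\]
Here $\Phi_r$ and $\Phi_w$ are the partial derivatives of $\Phi(t,r,w)$.

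The following \emph{counting rule} is read off from the formulas. Each term of $rS_0$ and of $\Phi$ is a bounded smooth function of $Q,w,h_1$ times three factors. One factor is $w$ or $w_s$. The other two are among $\Lambda$, $w$, $w_s$, $Q_s$, $Q_{ss}$, $h_1$, $r^{-2}h_1$, and the $r\partial_r$ derivatives of the last two. Each term contains either two $s$-derivatives or a factor of the type $r^{-2}h_1$. The rule persists under differentiation in $s$, with one more $s$-derivative each time. Note that
\[
|\partial_s^iQ|\lesssim t^{-i}\Lambda\quad(i\ge1),\qquad |h_1|+t^2r^{-2}|h_1|\lesssim\Lambda\log(2+R).
\]

Let $|\varphi|_H^2=\|\varphi_r\|^2+\|V^{1/2}\varphi\|^2$, with inner product $(\cdot,\cdot)_H$. If $V\gtrsim r^{-2}$ on $r\le m$, then
\begin{equation}\label{eq:log}
|\varphi(r)|\lesssim\la\log_+(r/m)\ra^{1/2}|\varphi|_H .
\end{equation}
A finite energy solution of $\varphi_{ss}+H\varphi=\mathcal S$, with $\mathcal S\in L^1_tL^2$, satisfies
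\begin{equation}\label{eq:energy}
\frac12\partial_s\big(\|\varphi_s\|^2+|\varphi|_H^2\big)=\la\mathcal S,\varphi_s\ra-\int_0^ta\varphi^2dr-\frac t2\big[(\varphi_s-\varphi_r)^2+V\varphi^2\big]_{r=t}.
\end{equation}
Finally, $(ra)_r=2a\cos U+\eta U_s\cos U+\eta_s\sin U$. An integration by parts therefore gives
\begin{equation}\label{eq:sign}
2\la aA^*\varphi,\varphi\ra=-2\int_0^ta\varphi^2dr+\int_0^t(\eta U_s\cos U+\eta_s\sin U)\varphi^2dr-\big[ta\varphi^2\big]_{r=t}.
\end{equation}
The bubble shrinks, so $a$ is positive to leading order. The main terms in \eqref{eq:energy} and \eqref{eq:sign} thus have a good sign.

\section{Removal of the singularity and the proof of Theorem~\ref{thm:A}}\label{sec:A}

We use Lemmas~\ref{lem:Cauchy} and \ref{lem:F} with $k=2$. Define the true scale $m(t)$ by $U(t,m)=\pi/2$, and put
\begin{gather*}
d=m-\mu,\qquad g=U-Q_m,\qquad \Lambda_m=\sin Q_m,\\
X=\frac d{t^2},\qquad\kappa=\Big(\frac\mu m\Big)^{\frac1{2+2\nu}},\qquad E=\|\eta_s\|^2+|\eta|_H^2 .
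\end{gather*}
As long as $\mu<m\le b^{-1/2}\mu$, we shall propagate the bounds
\begin{equation}\label{eq:boot}
E^{1/2}\le\sigma^{1/4}\kappa X,\qquad|d_s|\le\sigma^{-1/8}\kappa\,d/t,\qquad\|g\|_{L^\infty}+\|g/r\|\le b^{1/4}.
\end{equation}
Since $Y=\partial_\mu Q_\mu$, at $t=t_0$ we have $d=\delta+O(\delta^2)$ and $d_s=O(\delta^2)$. Also $(\eta,\eta_s)=\delta\,\partial_r[\chi(r/t_0)]\,(Y,Y_s)+O(\delta^2)$, so $E^{1/2}\lesssim X$. Hence \eqref{eq:boot} holds strictly at $t_0$ for small $\delta$.

Assume \eqref{eq:boot} on some time interval. Then
\[
m/t\le b^{1/2},\quad\kappa\ge b^{1/4},\quad tE^{1/2}\le\sigma^{1/4}b^{1/2},\quad|m_s|\lesssim\kappa m/t,\quad m_s\le\sigma^{-1/8}m/t .
\]
In particular $U_r(t,m)=m^{-1}+\eta(m)>0$, so $m$ remains well defined and $C^1$. Moreover $(\log d)'=o(1)$ and $(\log\kappa)'\ge-\frac12-o(1)$. Consequently
\begin{equation}\label{eq:rates}
(\log(\kappa d/t))'\ge\tfrac13,\qquad(\log(\kappa X))'\ge1 .
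\end{equation}

\emph{Step 1: pointwise bounds.} We have $g(m)=0$ and $g_r=(\cos Q_m+\varpi)g/r+\eta$, with $|\varpi|\lesssim|g|(\Lambda_m+|g|)$. Since $\int|\varpi|\,dr/r\lesssim b^{1/4}$, the homogeneous solution is comparable to $\Lambda_m$. The same is true for the kernel of $A$. Next,
\[
Ag_s=\eta_s+m_s(\cos Q_m-\cos U)\Lambda_m/(mr),\qquad g_s(m)=-m_s\eta(m).
\]
Integrate both equations from $r=m$. Using \eqref{eq:log} in the first and Cauchy--Schwarz in the second, we get
\begin{equation}\label{eq:g}
|g|\lesssim r\la\log(r/m)\ra E^{1/2},\qquad|g_s|\lesssim E^{1/2}.
\end{equation}
This improves the third bound in \eqref{eq:boot}. By Lemma~\ref{lem:Cauchy}, the solution can be continued. Next we have
\begin{equation}\label{eq:ws}
w_s=g_s-d_s\frac{\Lambda_m}m+\mu_s\Big(\frac\Lambda\mu-\frac{\Lambda_m}m\Big),\qquad\frac\Lambda\mu-\frac{\Lambda_m}m=\frac\Lambda\mu\cdot\frac{m^2-\mu^2}{r^2+m^2},
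\end{equation}
and $Q-Q_m=2\arctan\frac{rd}{r^2+\mu m}$. Put $\Omega=\min(1,m/r)^{0.9}$ and $\Omega^\sharp=\kappa\Omega+\Lambda\log(2+R)\lesssim\Omega$. Then
\[
|w|\lesssim\frac dm\Omega,\qquad t|w_s|\lesssim\frac dm\Omega^\sharp,\qquad\int_0^t\Omega^2\Omega^\sharp\la\log_+(r/m)\ra\,dr\lesssim\kappa m .
\]

\emph{Step 2: the sources.} The derivative $\partial_sS_0$ contains $w_{ss}$ only through the term $2aw_{ss}$. By \eqref{eq:first}, we may write $\partial_sS_0=-2aA^*\eta+G+2aF$. The counting rule gives
\[
r|S_0|+tr|G|+|\Phi|\lesssim\frac dm\,t^{-2}\,\Omega^2\Omega^\sharp .
\]
Hence, by \eqref{eq:log}, $|\la S_0,\eta\ra|+t|\la G,\eta\ra|\lesssim\kappa XE^{1/2}$.

Lemma~\ref{lem:F} applies with $D=\sigma^2d/t$. It gives $\|F\|\lesssim\sigma^3bX$ and $t\|AF\|\lesssim\sigma^2\gamma X$. Also $\|\eta^2\sin U/r\|\lesssim\sigma E$, $\;t\|\Phi_w\eta\|\lesssim\sigma^3bE^{1/2}$, and $t\|a\|\lesssim1$. Therefore
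\[
t|\la\Err_0,\eta_s\ra|+t|\la aF,\eta\ra|\lesssim(1+b^{-1/3}\gamma)(\kappa X)^2 .
\]

\emph{Step 3: the energy.} Let $I=\frac12E-\la S_0,\eta\ra$. By \eqref{eq:energy} and \eqref{eq:sign},
\begin{equation}\label{eq:crude}
\begin{split}
I_s\le{}&-3\int_0^ta\eta^2dr-\la G+2aF,\eta\ra+\la\Err_0,\eta_s\ra\\
&+\int_0^t(\eta U_s\cos U+\eta_s\sin U)\eta^2dr+t\big[S_0\eta-a\eta^2\big]_{r=t}.
\end{split}
\end{equation}
We have $U_s=-m_s\Lambda_m/m+g_s$ and $m_s\le\sigma^{-1/8}m/t$. By \eqref{eq:g}, the first term on the right is therefore at most $C\sigma^{-1/8}E/t$. The cubic integral is $O(\sigma^2E^{3/2})$. The boundary terms are $O(b^c(\kappa X)^2/t)$, because $\Omega(t)\le b^{0.45}$. Thus
\[
I'\lesssim(\sigma^{3/8}+b^{-1/3}\gamma)(\kappa X)^2 .
\]
Integrating with the help of \eqref{eq:rates} gives $E\lesssim\sigma^{3/8}(\kappa X)^2$. This improves the first bound in \eqref{eq:boot}.

\emph{Step 4: the scale.} Let $\rho=\sqrt{tm}$, $\zeta=\chi(r/\rho)\Lambda_m/m$ and $P=\la w_s,\zeta\ra$. By \eqref{eq:ws},
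\[
P=-\big(2\log(t/m)+O(1)\big)d_s+O(\kappa d/t),\qquad\log(t/m)\ge\nu\sigma/2 .
\]
By \eqref{eq:first}, $P_s=-\la\eta,A\zeta\ra+\la\Phi+F,\zeta\ra+\la w_s,\zeta_s\ra$. We estimate the three terms.

First, $A\zeta=\partial_r[\chi(r/\rho)]\Lambda_m/m+(\cos Q_m-\cos U)\zeta/r$ and $r\zeta\lesssim1$. So the first term is $O(\sigma^{1/2}E^{1/2})$. The second term is $O(\kappa X)$ by Step 2. The third is also $O(\kappa X)$, because
\[
|w_s|\lesssim\frac{\kappa d}{tr}+E^{1/2},\qquad t|\zeta_s|\lesssim\frac{m^2r}{(r^2+m^2)^2}+\frac{\mathbf 1_{r\sim\rho}}r .
\]
Hence $|P'|\lesssim\sigma^{3/4}\kappa d/t$. By \eqref{eq:rates}, $|P|\lesssim\sigma^{3/4}\kappa d/t$, and so $|d_s|\lesssim\sigma^{-1/4}\kappa d/t$. This improves the second bound in \eqref{eq:boot}.

\emph{Step 5: conclusion.} Since $(\log d)'=o(1)$, there is a first time $t_*>0$ at which $m=b^{-1/2}\mu$. At that time $m/t=b^{1/2}$, and $\kappa$ is a positive power of $b$. Recall that $u=Q_m+g+h$ and that $\|h\|_{E(t)}+\|h\|_{L^\infty}\lesssim b\sigma$. By \eqref{eq:boot} and \eqref{eq:g}, at $t=t_*$,
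\[
\|u_s\|+\|u_r-\sin u/r\|+|u(t,t)-Q_m(t)|\lesssim\sigma^2\kappa\,m/t+b\sigma=o(m/t).
\]
Therefore
\[
\calE(t_*)=\tfrac12\|u_s\|^2+\tfrac12\|u_r-\sin u/r\|^2+1-\cos u(t_*,t_*)=2-(2+o(1))(m/t_*)^2<2 .
\]
This proves Theorem~\ref{thm:A}.\qed

\section{Separation of the dynamics into modes and remainder}\label{sec:modes}

From now on $k=\cn+1$, $j=k-2$, and $\theta=t^k/\mu=t^{\cn-\nu}\le1$. Put
\[
w_i=\theta^{-1}t^i\partial_s^iw,\qquad\eta_i=t^{i-j}\partial_s^i\eta,\qquad f=\eta_j,\qquad E=\|f_s\|^2+|f|_H^2 .
\]
With $\Xi=\int\chi(b^{1/2}R)\Lambda^2R\,dR\sim\sigma$, define
\[
x_i=\Xi^{-1}\int w_i\,\chi(b^{1/2}R)\Lambda\,R\,dR,\qquad x=(x_0,\dots,x_{k-1}).
\]
Let $J$ be the $k\times k$ matrix with diagonal $k,k-1,\dots,1$, with ones just above the diagonal, and with zeros elsewhere. It is diagonalizable, so we may choose the Euclidean norm on $\R^k$ such that $Jx\cdot x\ge|x|^2$. The size of the perturbation is measured by
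\[
N=|x|+\sigma^{-1/4}E^{1/2},\qquad\alpha=\theta N .
\]

We first show that $N$ controls all lower order quantities. Let $e_i=(k-i)/(20k)$ and
\[
\omega_i=\Lambda+b^{1-e_i}\min(1,R\la\log R\ra)\quad(i\le k-2),\qquad\omega_{k-1}=\Lambda+b^{1-e_{k-1}} .
\]
In the cone, $\omega_i\lesssim\omega:=R^{0.9}\la R\ra^{-1.8}$ for $i\le k-2$, and $\omega_{k-1}\lesssim\bar\omega:=\la R\ra^{-0.9}$. Define
\[
W_i=\sup\frac{|w_i|}{\omega_i}\quad(i\le k-1),\qquad\widetilde W_i=\sup\frac{|\eta_i|}{\min(R,1)\la R\ra^{e_{i+2}}}\quad(i\le k-3).
\]
Let $W$ be the sum of $N$ and of all the $W_i$ and $\widetilde W_i$. By Sobolev embedding, $W$ is finite and continuous in time.

\begin{lemma}\label{lem:point}
There is $\alpha_1>0$ such that $\theta W\le\alpha_1$ implies
\[
W\lesssim N,\qquad\|w\|_{E(t)}\lesssim\alpha,\qquad\big|w_0|_{R=1}-x_0\big|\lesssim(\alpha+b^c)N .
\]
It also implies the continuation bounds of Lemma~\ref{lem:Cauchy}.
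\end{lemma}

\begin{proof}
Differentiate the definition of $\eta$, and the second equation in \eqref{eq:first}, with respect to $s$. This gives
\begin{align}
\Lambda\,\partial_R(w_i/\Lambda)&=b^2\eta_i+\calR_i&&(i\le k-1),\label{eq:a}\\
(R\Lambda)^{-1}\partial_R(R\Lambda\,\eta_i)&=w_{i+2}-\widetilde\calR_i&&(i\le k-2),\label{eq:b}
\end{align}
where
\begin{align*}
R|\calR_i|&\lesssim\Lambda^2\sum_{i'<i}|w_{i'}|+\theta W^2\omega^2\bar\omega,\\
|\widetilde\calR_i|&\lesssim\frac{\omega^2}R\Big(\sum_{i'<i}|\eta_{i'}|+\theta W|\eta_i|\Big)+\omega^3\sum_{i'\le i}W_{i'}+\theta^{-1}t^{i+2}|\partial_s^iF| .
\end{align*}
Lemma~\ref{lem:F} applies with $D=b^{0.95}\theta W$. So the last term has $L^2(R\,dR)$ norm $\lesssim\sigma b^{0.95}W$. If $\nu>1$, it is also pointwise $\lesssim\sigma b^{1.95}W$.

For $i\le k-3$, integrate \eqref{eq:b} from $R=0$. Since $R\Lambda$ is increasing, $|\eta_i|\le\int_0^R|w_{i+2}-\widetilde\calR_i|$. By induction on $i$,
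\[
\sum\widetilde W_i\lesssim\sum W_i+(\theta W+b^c)W .
\]

By \eqref{eq:a}, $w_i=\Lambda\big(c_i+\int_1^R\Lambda^{-1}(b^2\eta_i+\calR_i)\big)$, where $c_i=w_i|_{R=1}$. The contribution of $\calR_i$ is $\lesssim\Lambda(\sum_{i'<i}W_{i'}+\theta W^2)$. The contribution of $b^2\eta_i$ is $\lesssim b^cW\omega_i$, for the following reasons.
\begin{itemize}
\item For $i\le k-3$, use the definition of $\widetilde W_i$, together with $bR\le1$ and $e_{i+2}<e_i$.
\item For $i=k-2$, use $|f|\lesssim\sigma^{1/2}E^{1/2}$.
\item For $i=k-1$, use $\|\eta_{k-1}\|_{L^2(R\,dR)}\le b^{-1}E^{1/2}$. By Cauchy--Schwarz the contribution is $\lesssim bE^{1/2}$.
\end{itemize}
On $1\le R\le b^{-1/2}$ we have $\omega_i\lesssim\Lambda$. Inserting the formula for $w_i$ into the definition of $x_i$ therefore gives
\[
|c_i-x_i|\lesssim\sum_{i'<i}W_{i'}+(\theta W+b^c)W .
\]
By induction, $\sum W_i\lesssim|x|+(\theta W+b^c)W$. Hence $W\lesssim N$. The remaining assertions follow from these bounds and from $w_r=\eta+O(|w|/r)$. For $k\ge3$, the integral in the formula for $w_0$ converges at $R=0$, so $|w|\lesssim r$.
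\end{proof}

\begin{lemma}\label{lem:modes}
If $\theta W\le\alpha_1$, then $x'=Jx+O(\sigma^{-1/4}N)$.
\end{lemma}

\begin{proof}
Write $x_i=t^{i-k}\la\partial_s^iw,\zeta\ra$, where now $\zeta=\chi(b^{1/2}R)\Lambda/(\mu\Xi)$. Then
\[
x_i'=(k-i)x_i+x_{i+1}+\int w_i\,\mu t\,\zeta_s\,R\,dR .
\]
We have
\[
\mu t|\zeta_s|\lesssim\sigma^{-1}\big(\la R\ra^{-3}+R^{-1}\mathbf 1_{R\sim b^{-1/2}}+\sigma^{-1}\Lambda\big),
\]
and $|w_i|\lesssim N\la R\ra^{-1}$ on the support of $\zeta$. So the integral is $O(N/\sigma)$.

It remains to bound $x_k$. Insert \eqref{eq:b} with $i=j$ and integrate by parts. The derivative falls only on $\chi$, so this term is $O(\sigma^{-1}\sigma^{1/2}E^{1/2})$ by \eqref{eq:log}. The term $\widetilde\calR_j$ contributes $O(\sigma^{-1}(N+E^{1/2}))$.
\end{proof}

\section{Key energy estimate}\label{sec:energy}

Throughout this section $\theta W\le\alpha_1$. We write $\tilde\gamma=b^c+b^{-1/10}\gamma$, so that $\int_\sigma^\infty\tilde\gamma\lesssim b^c$.

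\begin{proposition}\label{prop:energy}
There is an absolutely continuous function $I$ such that
\[
|I-\tfrac12E|\lesssim\sigma^{1/4}N^2,\qquad I'\le C\big(\sigma^{-3/4}+\alpha\sigma^{-1/2}+\tilde\gamma\big)N^2 .
\]
\end{proposition}

\subsection{The static problem}
For a source $G$, let $[G]$ be the infimum of $\|\la R\ra^{1/5}(r|G^0|+|G^1|)\|$ over all decompositions $G=G^0+r^{-1}\partial_r(rG^1)$. Unless stated otherwise, our bounds use $G^1=0$. By \eqref{eq:log}, $|\la G,\varphi\ra|\lesssim[G]\,|\varphi|_H$ when $\varphi(t)=0$ or $G^1=0$.

Let $H^{-1}G$ be the finite energy solution of $HZ=G$ with $Z(t)=0$. Let $\psi$ be the finite energy solution of $H\psi=0$ with $\psi(t)=1$.

\begin{lemma}\label{lem:static}
\begin{itemize}
\item[(a)] The function $Z=H^{-1}G$ satisfies $|Z|_H\lesssim[G]$ and $\|Z\|\lesssim t[G]/\sigma$. If $G^1=0$, then also $t|Z_r(t)|\lesssim[G]/\sigma$.
\item[(b)] If $|G|\le\mu^{-2}R^{-0.1}\la R\ra^{-3.6}$, then $|Z|+r|Z_r|\lesssim\log(1+R)$.
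\item[(c)] We have $0\le\psi\le1$, $\;0\le r\psi_r\lesssim\sigma^{-1}$, and $\psi+r\psi_r\lesssim\sigma^{-1}\log(1+R)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The first bound is Lax--Milgram. We have $(rZ_r+rG^1)_r=r(VZ-G^0)$ and $r^2V\lesssim\la R\ra^{-1.8}$. Integrating twice from $r=t$ gives
\[
Z=-\beta\log(t/r)+O([G]R^{-1/5})\qquad(R\ge1),
\]
with a constant $\beta$ that equals $tZ_r(t)$ if $G^1=0$. Evaluating at $R=1$ gives $|\beta|\lesssim[G]/\sigma$. The bound on $\|Z\|$ follows.

(b) On $R\le1$ we have $V\ge\frac32r^{-2}$, so a multiple of $R$ is a barrier. Then use $rZ_r=\int_0^r(VZ-G)\,r'dr'$.

(c) The function $\psi$ minimizes $|\cdot|_H$ for its boundary value. Comparison with $\log_+R/\log(1/b)$ gives $t\psi_r(t)=|\psi|_H^2\lesssim\sigma^{-1}$. Both $\psi$ and $r\psi_r=\int_0^rV\psi\,r'dr'$ are increasing, so $\psi(\mu)\lesssim\sigma^{-1}$. Conclude as in (b).
\end{proof}

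\subsection{The source terms}
Applying $\partial_s^j$ to \eqref{eq:eta} gives
\[
f_{ss}+Hf=S+\Err,\qquad S=\partial_s^jS_0-[\partial_s^j,V]\eta,\qquad\Err=\partial_s^j\Err_0 .
\]
The top order terms in $S_s$ are $2a\,\partial_s^kw$ and $-jV_sf$. Eliminating $\partial_s^kw$ by \eqref{eq:first}, we obtain
\[
S_s=Lf+G+G_F,\qquad L=-2aA^*+2ja/r,\qquad G_F=2a\,\partial_s^jF .
\]
Both $S$ and $G$ involve only the $w_i$ with $i\le k-1$ and the $\eta_i$ with $i\le k-3$.

\begin{lemma}\label{lem:sources}
Let $M=N+\alpha E^{1/2}+\|\Lambda f/r\|$.
\begin{itemize}
\item[(a)] We have $|S|\lesssim N\mu^{-2}R^{-0.1}\la R\ra^{-3.6}$, $\;t[G]\lesssim N$, and $t[G_F]+t\|\Err\|\lesssim\sigma^{-1}\tilde\gamma N$.
\item[(b)] With $G^1\neq0$ allowed, $t^2[G_s]+t[Lf]\lesssim M$.
\item[(c)] We have $t[L\varphi]+t[V_s\varphi]\lesssim|\varphi|_H$. If $|\varphi|+r|\varphi_r|\le\log(1+R)$, then
\[
t[L\varphi]+t[V_s\varphi]\lesssim1,\qquad t^2[L_s\varphi]+t^2[V_{ss}\varphi]\lesssim1+\theta E^{1/2}.
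\]
\item[(d)] We have $t\int_0^ta\varphi^2dr\ge c\|\Lambda\varphi/r\|^2-Cb^c|\varphi|_H^2$. If $\varphi(t)=0$, then $t\la L\varphi,\varphi\ra\ge-Cb^c|\varphi|_H^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Lemma~\ref{lem:point} and the counting rule,
\[
|S|\lesssim N\mu^{-2}R^{-1}\omega\bar\omega^2,\qquad t|G|\lesssim N\mu^{-2}R^{-1}\bar\omega^3 .
\]
The terms coming from $[\partial_s^j,V]\eta$ obey the same bounds, since $|\eta_i|\lesssim N\min(R,1)\la R\ra^{0.05}$ for $i\le k-3$. The terms containing $F$ are covered by Lemma~\ref{lem:F} with $D\sim b^{0.95}\alpha$, and by $tr|a|\lesssim\omega\bar\omega$. Finally, use $t^j=\theta b/t$ and $|\Phi_w|\lesssim t^{-2}\omega^2$ to get
\[
t\|\partial_s^j(\eta^2\sin U/r)\|\lesssim b^{0.8}\alpha N,\qquad t\|\partial_s^j(\Phi_w\eta)\|\lesssim\sigma bN .
\]

(b) Terms of $G_s$ containing neither $w_k$ nor $f$ are bounded like $G/t$. By \eqref{eq:b}, $\|w_k\|_{L^2(R\,dR)}\lesssim E^{1/2}+N$. A nonlinear term containing $w_k$ or $f$ is at most
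\[
Ct^{-2}\mu^{-2}\alpha\,\bar\omega^2R^{-1}(|w_k|+|f|/R),
\]
so it contributes $\alpha(E^{1/2}+N)$. The linear terms have the form $t^{-2}\mu^{-2}(c_1w_k+c_2f)$, with
\[
|c_1|+R|\partial_Rc_1|+R|c_2|\lesssim R^{-1}\Lambda^2\log(2+R).
\]
Replace $w_k$ by means of \eqref{eq:b}, and write $c_1f_R=R^{-1}\partial_R(Rc_1f)-R^{-1}(Rc_1)_Rf$. These terms then contribute $O(M)$. The same argument applies to $Lf$.

(c) This follows from $tr|a|\lesssim\omega\bar\omega$ and $t^2r|a_s|\lesssim\bar\omega^2+\theta\omega|w_2|$. When $k=2$, use the $L^2$ bound on $w_k$.

(d) We have $tQ_s=(1+\nu)\Lambda$. By Lemma~\ref{lem:point},
\[
tra=(1+\nu)\Lambda^2+O(\alpha\omega_0\omega_1)\ge c\Lambda^2-Cb^{0.95}\min(1,R^{0.9}).
\]
Together with \eqref{eq:log}, this proves the first bound. For the second, use \eqref{eq:sign}. The main term of $\la L\varphi,\varphi\ra$ is $2(1+j)\int a\varphi^2dr$. The cubic integral is $O(b^c|\varphi|_H^2/t)$, since $\|\eta\|_{L^\infty}+\|\eta_s\|\lesssim b^{0.9}\alpha/t$.
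\end{proof}

\subsection{Proof of Proposition~\ref{prop:energy}}
Let $y=f(t,t)$ and $\Gamma=H^{-1}S$, and put
\[
f^\flat=f-\Gamma,\qquad f^\sharp=\Gamma+y\psi,\qquad\tilde f=f-f^\sharp,\qquad Z=H^{-1}(Lf^\sharp+G-V_s\Gamma).
\]
Then $\tilde f(t)=0$. Since $|y|\lesssim\sigma^{1/2}E^{1/2}$, Lemmas~\ref{lem:static} and \ref{lem:sources} give
\begin{gather*}
|\Gamma|+r|\Gamma_r|+|f^\sharp|+r|f^\sharp_r|\lesssim N\log(1+R),\qquad |\Gamma|_H+t|Z|_H\lesssim N,\\
t|\Gamma_r(t)|+t^2|Z_r(t)|+\|Z\|\lesssim N/\sigma .
\end{gather*}
Also $|\tilde f|_H\le|f^\flat|_H\lesssim E^{1/2}+N$, since $\tilde f$ is the orthogonal projection of $f^\flat$ onto the functions vanishing at $r=t$. Define
\[
I=\tfrac12\|f_s\|^2+\tfrac12|f^\flat|_H^2-\la f_s,Z\ra .
\]
The first assertion follows from the bounds just listed.

Differentiating a Dirichlet problem on the moving interval gives
\begin{equation}\label{eq:moving}
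\partial_s(H^{-1}\mathcal G)=H^{-1}(\mathcal G_s-V_sH^{-1}\mathcal G)+(H^{-1}\mathcal G)_r(t)\,\psi .
\end{equation}
Likewise $\psi_s=-H^{-1}(V_s\psi)+\psi_r(t)\psi$. In particular,
\[
\Gamma_s=H^{-1}(L\tilde f+G_F)+Z+\Gamma_r(t)\psi .
\]
Since $f_{ss}+Hf^\flat=\Err$, the computation behind \eqref{eq:energy} gives
\[
\partial_s\big(\tfrac12\|f_s\|^2+\tfrac12|f^\flat|_H^2\big)\le-B-\int_0^ta(f^\flat)^2dr-(f^\flat,\Gamma_s)_H+\la\Err,f_s\ra ,
\]
where $B=\frac t2(f_s-f_r^\flat)^2|_{r=t}$. The three parts of $(f^\flat,\Gamma_s)_H$ are computed from
\[
(f^\flat,H^{-1}\mathcal G)_H=\la\mathcal G,\tilde f\ra,\qquad(f^\flat,Z)_H=\la\Err-f_{ss},Z\ra,\qquad(f^\flat,\psi)_H=y\,t\psi_r(t).
\]
Therefore
\[
I_s\le-B-\int_0^ta(f^\flat)^2dr-\la L\tilde f+G_F,\tilde f\ra-\Gamma_r(t)\,y\,t\psi_r(t)-\la f_s,Z_s\ra+\la\Err,f_s-Z\ra .
\]

It remains to bound $Z_s$. Put $\ell=\|\Lambda f^\flat/r\|$, so that $M\lesssim N+\alpha E^{1/2}+\ell$. Along the cone, $y_s=(f_s-f_r)|_{r=t}$, whence $t|y_s|\lesssim(tB)^{1/2}+N$. By \eqref{eq:moving} and Lemma~\ref{lem:sources}(b), each of $t\Gamma_s$ and $ty\psi_s$ is a function of $|\cdot|_H$ norm $O(M)$ plus $O(\sigma N)\psi$. Lemma~\ref{lem:sources}(b),(c) now gives
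\[
t^2\big[\partial_s(Lf^\sharp+G-V_s\Gamma)-V_sZ\big]\lesssim M+(tB)^{1/2}.
\]
By \eqref{eq:moving} and Lemma~\ref{lem:static}(a), $t\|Z_s\|\lesssim\sigma^{-1}(M+(tB)^{1/2})$. Together with Lemma~\ref{lem:sources}(a),(d), this yields
\[
I'\le-tB-c\ell^2+C\sigma^{-1}E^{1/2}\big(N+\alpha E^{1/2}+\ell+(tB)^{1/2}\big)+C\tilde\gamma N^2 .
\]
Absorb $\ell$ and $B$ into the negative terms, and use $E^{1/2}\le\sigma^{1/4}N$.\qed

\section{The shooting argument and the proof of Theorem~\ref{thm:B}}\label{sec:B}

Let $\sigma_0=|\log t_0|$ and fix $0<\alpha_0\ll\alpha_1$. For small data, $\theta W\le\alpha_1$ holds at $\sigma_0$. By Lemma~\ref{lem:point} and continuity, this bound persists, and the solution continues to exist, as long as $\alpha\le\alpha_0$. During that time, Lemma~\ref{lem:modes} gives
\begin{equation}\label{eq:x}
|x|'\ge|x|-C\sigma^{-1/4}N .
\end{equation}

\subsection{The dichotomy}

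\begin{lemma}\label{lem:escape}
Suppose that at some time $\sigma_1$ we have $\theta W\ll\alpha_0$, $x\ne0$ and $E^{1/2}\le\sigma^{1/4}|x|$. Then {\rm(U)} holds, with $c_0\sim\alpha_0$.
\end{lemma}

\begin{proof}
While $E^{1/2}\le2\sigma^{1/4}|x|$ and $\alpha\le\alpha_0$, we have $N\le3|x|$, and so $|x|'\ge(1-C\sigma^{-1/4})|x|$. Integrating Proposition~\ref{prop:energy} then gives
\[
E\le E(\sigma_1)+C\sigma^{1/4}|x|^2\le2\sigma^{1/2}|x|^2 .
\]
So the first condition persists. Since $\cn-\nu<1$, the quantity $\theta|x|$ grows exponentially. It reaches $\alpha_0/3$ at some time $\sigma_2\ge\sigma_1+1$.

On $[\sigma_2-1,\sigma_2]$, the function $x$ lies within $O(\sigma^{-1/4}|x(\sigma_2)|)$ of a solution of $x'=Jx$. The first component of a nonzero solution of this system cannot vanish on an interval. Hence $|x_0|\gtrsim|x(\sigma_2)|$ at some time in $[\sigma_2-1,\sigma_2]$. At that time Lemma~\ref{lem:point} gives $|w(t,\mu)|\gtrsim\alpha_0$, provided $\alpha_0$ is small. Finally, $|w|\lesssim\|w\|_{E(t)}$.
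\end{proof}

\begin{lemma}\label{lem:trap}
Let $\delta$ and the data be small, with $E(\sigma_0)\le\delta^2/4$. As long as $|x|\le\sigma^{-1/4}\delta$, we have $E\le\delta^2/2$. If $|x|=\sigma^{-1/4}\delta$ at the end of such an interval, then $|x|'>0$ there.
\end{lemma}

\begin{proof}
While $E\le\delta^2$, we have $\alpha\le N\le2\sigma^{-1/4}\delta$. Hence $I'\lesssim(\sigma^{-5/4}+\tilde\gamma)\delta^2$. Integration gives $E\le E(\sigma_0)+C\sigma_0^{-1/4}\delta^2$. The last assertion follows from \eqref{eq:x}.
\end{proof}

Given $p\neq0$, take $\delta=C\|p\|$ with $C$ so large that $E(\sigma_0)\le\delta^2/4$ and $|x(\sigma_0)|<\sigma_0^{-1/4}\delta$. If $|x|<\sigma^{-1/4}\delta$ for all times, then (S) holds by Lemma~\ref{lem:point}. Otherwise Lemma~\ref{lem:escape} applies at the first time of equality, and (U) holds. The two cases exclude each other for small $p$.

\subsection{The space $\calU$}
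Let $\mathsf x$ and $\mathsf T$ be the derivatives at $p=0$ of the maps $p\mapsto x(\sigma_0)$ and $p\mapsto(f,f_s)(\sigma_0)$. The target of $\mathsf T$ carries the norm $E^{1/2}$, with $V$ evaluated at $Q$.

In terms of $z=w/r$, the linearization of $\eta$ is $rz_r+(1-\cos Q)z$. So $\mathsf T$ differs from the operator
\[
(z,z_s)\mapsto(r\partial_r\partial_s^jz,\;r\partial_r\partial_s^{j+1}z),\qquad\text{with }\partial_s^2\text{ replaced by }\Delta_{\R^4},
\]
by terms with fewer derivatives. These terms are compact by Rellich's theorem. On radial functions in the ball, $\Delta$ and $r\partial_r$ are onto between the relevant spaces, each with a one-dimensional kernel. The displayed operator contains $k-2$ factors $\Delta$ and two factors $r\partial_r$ in total. Hence $\mathsf T$ is Fredholm of index $k$.

Apply Lemma~\ref{lem:point} to the data $\tau p$ and let $\tau\to0$. This shows that $\mathsf x$ is injective on $\ker\mathsf T$. So $\ker\mathsf T$ has dimension exactly $k$. Approximating a basis by smooth data, we obtain a space $\calU$ on which $\mathsf x$ is an isomorphism onto $\R^k$ and
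\begin{equation}\label{eq:U}
\|\mathsf Tq\|\le\tfrac1{10}|\mathsf xq|\qquad(q\in\calU).
\end{equation}

\subsection{Proof of (i) and (ii)}
If $q\neq0$ and $\|q\|\ge C\|p\|$, then \eqref{eq:U} gives $E^{1/2}\le|x|$ and $x\ne0$ at $\sigma_0$ for the data $p+q$. Lemma~\ref{lem:escape} proves (ii).

For (i), let $p\ne0$, let $\delta=C_1\|p\|$ with $C_1$ large, and let $\mathbb B=\{q\in\calU:|\mathsf xq|\le2\sigma_0^{-1/4}\delta\}$. For the data $p+q$ with $q\in\mathbb B$, we have
\[
E(\sigma_0)\le\delta^2/4,\qquad|x(\sigma_0)-\mathsf xq|\le\tfrac12\sigma_0^{-1/4}\delta .
\]
Suppose that for each $q\in\mathbb B$ there is a first time $\sigma(q)\ge\sigma_0$ with $|x|\ge\sigma^{-1/4}\delta$. By Lemma~\ref{lem:trap}, the function $\sigma(q)$ is continuous. On $\partial\mathbb B$ it equals $\sigma_0$. Thus $q\mapsto(x/|x|)(\sigma(q))$ maps $\mathbb B$ continuously to the sphere, and its restriction to $\partial\mathbb B$ is homotopic to $\mathsf xq/|\mathsf xq|$. This contradicts Brouwer's theorem. So for some $q\in\mathbb B$ we have $N\lesssim\sigma^{-1/4}\delta$ for all times. Then (U) fails, and $p+q\in\calW$.

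\subsection{Proof of (iii)}
Let $\nu<\frac12$, so that $k=2$ and $f=\eta$. Take two solutions with data $p^1+q^1$ and $p^2+q^2$ in $\calW$. Hats will denote differences. Define $\hat E$, $\hat N$, $\hat W$ from $(\hat w,\hat\eta)$, with $V$ evaluated at $Q$. Both solutions have $E\le1$ and $N\lesssim\sigma^{-1/4}$, so $\hat N$ is bounded.

The nonlinear terms in Lemmas~\ref{lem:F}, \ref{lem:point} and \ref{lem:modes} were estimated as products. Their differences obey the same estimates, with one factor replaced by its difference. Hence $\hat W\lesssim\hat N$ and $\hat x'=J\hat x+O(\sigma^{-1/4}\hat N)$.

In the equation for $\hat\eta$, freeze $H$ at $U=Q$, and keep as the source only the part of $S_0$ that is linear in $(w,w_s)$. The differences of the rest of $S_0$, and of $(V(U)-V(Q))\eta$, have $L^2$ norm
\[
\lesssim\sigma\,\theta\mu^{-1}\hat N=\sigma\,t^{1-2\nu}\,\hat N/t .
\]
Because $\nu<\frac12$, they can be included in the error term, after decreasing $c$ in $\tilde\gamma$.

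Now repeat the computation \eqref{eq:crude}. Here $a=Q_s\Lambda/r\ge0$, there is no cubic integral, and the linear source and the corresponding $tG$ have $[\cdot]$ norm $\lesssim\hat N$. We obtain a function $\hat I=\frac12\hat E+O(\sigma^{1/4}\hat N^2)$ with
\[
\hat I'\lesssim(\sigma^{1/4}+\tilde\gamma)\hat N^2 .
\]

Let $M=\sup_\sigma e^{-(\sigma-\sigma_0)/2}\hat N$, which is finite. Integrate the equation for $\hat x$ from $\sigma=\infty$, and the inequality for $\hat I$ from $\sigma_0$. This gives
\[
|\hat x|\lesssim\sigma_0^{-1/4}Me^{(\sigma-\sigma_0)/2},\qquad\hat E\le\hat E(\sigma_0)+C\sigma^{1/4}M^2e^{\sigma-\sigma_0}.
\]
For large $\sigma_0$ it follows that $M\lesssim\sigma_0^{-1/4}\hat E(\sigma_0)^{1/2}$, and then that $|\hat x(\sigma_0)|\le\hat E(\sigma_0)^{1/2}$. By \eqref{eq:U} and the $C^1$ dependence on the data, $\|q^1-q^2\|\lesssim\|p^1-p^2\|$. This completes the proof of Theorem~\ref{thm:B}.\qed

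\section{Comparison with the resonant equation of \cite{KM}}\label{sec:KM}

This section is formal, and nothing above depends on it. We use the notation and numbering of the arXiv version of \cite{KM}. Primes now denote $d/d\tau$, and we write $\beta=\lambda'/\lambda$ and $\phi_0=R/(1+R^2)$.

In \cite{KM} the resonant part $c(\tau)\phi_0$ of the perturbation solves, apart from a lower order term,
\[
c''+3\beta c'+(\beta'+2\beta^2)c+h=0,\qquad h=\lim_{R\to0}R^{-1}\mathcal D^*\mathcal D\veps .
\]
Lemma 10.8 there asserts that the feedback of $c$ on $h$ through the commutator terms is small. Its proof meets a boundary term equal to a multiple of $\lim_{R\to0}R^{-1}g$, where $\mathcal Dg=S$ and $S$ is the source. The proof takes $g=\chi_{R\lesssim\tau}\phi_0\int_0^RS/\phi_0$, for which the limit vanishes. However, $\mathcal Dg$ then differs from $S$ by a term containing the derivative of the cutoff, and this term is not negligible. The primitive that decays faster than $\phi_0$ is $g=-\phi_0\int_R^\infty S/\phi_0$, for which the limit is $-\int_0^\infty S/\phi_0$.

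Take $S=-\mathcal R$, with $\mathcal R$ the commutator terms of \cite[Section 3.1]{KM} evaluated at $\veps=c\phi_0$. To leading order this gives $h=-4\beta c'-2(\beta^2+\beta')c$. The equation for $c$ becomes
\[
(c'-\beta c)'=0 .
\]
Its solutions $c=\lambda$ and $c=\lambda t$ both grow. They are exactly the modes $d=1$ and $d=t$.

\end{document}
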